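\documentclass[11pt, letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}^1}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Std}{\mathrm{Std}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\sems}{\mathrm{ss}}
\newcommand{\cO}{\mathcal O}
\newcommand{\sG}{\mathsf G}
\newcommand{\ab}{\lvert\cdot\rvert}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
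\DeclareMathOperator{\Mant}{Mant}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{tr}

\title[A local proof of Fargues--Scholze compatibility]{A local proof of
Fargues--Scholze compatibility for special orthogonal and unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a special orthogonal or unitary group over a $p$-adic field. We give
a short local proof that the Fargues--Scholze parameter of an irreducible
representation of $G$ is the semisimplification of its classical parameter, up
to the outer automorphism in the even orthogonal case. The theorem is due to
Peng in the unramified case with $p>2$, and to Daniels, van Hoften, Kim and
Zhang in general. Their proofs use the cohomology of Shimura varieties. Ours
uses the constant term of a minuscule Hecke operator, together with the fact
that $\mathfrak{so}_2$ has no nonzero nilpotent element.
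\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\mathbb Q_p$, and let $G$ be a special
orthogonal or unitary group over $K$. An irreducible smooth representation $\pi$
of $G(K)$ has two Langlands parameters. The classical one,
\[
\rec_G(\pi)\colon W_K\times\SL_2(\mathbb C)\longrightarrow{}^LG,
\]
comes from the endoscopic classification \cite{Art13,Mok15,KMSW,CZ21,Ish24}. For
an orthogonal group in $2n$ variables it is defined only up to conjugation by
$\mathrm O_{2n}(\mathbb C)$. The other one,
\[
\rec_G^\FS(\pi)\colon W_K\longrightarrow{}^LG,
\]
is the semisimple parameter that Fargues and Scholze \cite{FS} extract from the
Hecke operators on $\Bun_G$. For a classical parameter $\phi$, put
$\phi^\sems(w)=\phi(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2}))$. The
compatibility problem asks whether
\begin{equation}\label{eq:compat}
\rec_G^\FS(\pi)=\rec_G(\pi)^\sems\quad\text{for all }\pi.
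\end{equation}
We give a new proof of the following theorem.

\begin{mainthm}\label{thm:A}
Let $p$ be any prime and $K/\mathbb Q_p$ any finite extension.
\begin{enumerate}
\item The identity \eqref{eq:compat} holds for the unitary group of every
Hermitian space over a quadratic extension of $K$.
\item It holds for the special orthogonal group of every quadratic space of odd
dimension over $K$.
\item For the special orthogonal group of every quadratic space of dimension
$2n$ over $K$, it holds up to conjugation by $\mathrm O_{2n}(\mathbb C)$.
\end{enumerate}
\end{mainthm}

\begin{rem*}
The statement is known, and our contribution is the proof.
\begin{enumerate}
\item The analogous result for $\GL_n$ is in \cite{FS}, and for its inner forms
in \cite{HKW22}.
\item Peng \cite[Theorem A]{Pen25a} proved Theorem~\ref{thm:A} when $p>2$, $K$
is unramified over $\mathbb Q_p$, and $G$ splits over an unramified extension.
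This followed work of Hamann \cite{Ham21} on $\mathrm{GSp}_4$ and of Bertoloni
Meli, Hamann and Nguyen \cite{BHN} on odd unitary groups.
\item Daniels, van Hoften, Kim and Zhang \cite{DHKZ} removed these restrictions,
using Igusa stacks of abelian type in place of basic uniformization. See also
the work of Shen and Wu \cite{SW26} on uniformization.
\item The proofs in \cite{Pen25a,DHKZ} globalize $\pi$ and find its parameter in
the cohomology of a Shimura variety. They need the $p$-adic geometry of that
variety, the Langlands--Kottwitz method, Arthur's multiplicity formula, and
automorphic Galois representations with local-global compatibility. We invoke
none of these. Like those authors, we take as given the classical local
correspondence and the case of $\GL_n$, whose own proofs are global.
\end{enumerate}
\end{rem*}

The global argument is replaced by the next theorem, which does not depend on
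the endoscopic classification. Let $K_1$ be $K$ in the orthogonal case and the
quadratic extension in the unitary case, and put $W=W_{K_1}$. Let $\psi_\pi$ be
the representation of $W$ obtained by composing $\rec_G^\FS(\pi)$ with the
standard representation. It is conjugate self-dual, of a sign $b(G)$ recalled in
\S\ref{ss:groups}.

\begin{mainthm}\label{thm:B}
Suppose that $G$ is not a torus and that $\pi$ is supercuspidal. Let $\rho$ be
an irreducible conjugate self-dual representation of $W$ of sign $b(G)$ and
dimension $d$, and let $\tau$ be the corresponding supercuspidal representation
of $\GL_d(K_1)$. If the Plancherel measure
$\mu(\tau\lvert\det\rvert^s\boxtimes\pi)$ vanishes at $s=0$, then $\rho$ occurs
in $\psi_\pi$.
\end{mainthm}

Theorem~\ref{thm:B} is proved in \S\ref{s:key}, and Theorem~\ref{thm:A} in
\S\ref{s:proof}.

\subsection{Outline of the argument}

We keep the inductive scheme of \cite{Ham21,BHN,Pen25a,DHKZ}. Both
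correspondences respect parabolic induction, and $\psi_\pi$ is constant on
discrete $L$-packets. This reduces Theorem~\ref{thm:A} to a supercuspidal $\pi$
whose classical parameter is a sum of distinct irreducible representations
$\rho$ of $W$. Each such $\rho$ satisfies the hypothesis of Theorem~\ref{thm:B},
and counting dimensions finishes the proof.

For Theorem~\ref{thm:B}, we induce $\tau\boxtimes\pi$ to a representation $\Pi$
of a larger group of the same type. The hypothesis implies that $\Pi$ is
irreducible and that its Jacquet module is a nonsplit self-extension of
$\tau\boxtimes\pi$. Let $T$ be the Hecke operator of the standard
representation, and let $y$ be the logarithm of the unipotent part of Frobenius
on the $\rho$-part of $T\Pi$. Suppose that $\rho$ does not occur in $\psi_\pi$.

Then $\rho$ occurs exactly twice in $\psi_\Pi$, and its multiplicity space is an
orthogonal plane. So on the spectral side $y$ is a nilpotent element of
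$\mathfrak{so}_2$ over a nonreduced ring, which forces $y\otimes y=0$. On the
other hand, the constant term of $T\Pi$ contains a Hecke transform of the
Jacquet module of $\Pi$. Since that module is nonsplit, $y\neq0$. Since $\Pi$ is
irreducible, the map $\Pi\to T^\vee T\Pi$ adjoint to $y$ is injective on $\Pi$,
and a second look at the constant term gives $y\otimes y\ne0$.

Several tools come from earlier work. The constancy on packets
(Proposition~\ref{prop:packet}) is obtained in \cite{DHKZ} from theorems of
Hansen \cite{Han26}. We include a direct proof from the character formula of
\cite{HKW22}, using a form of the averaging idea of Fu \cite{Fu25} on which
Hansen also builds. Lemma~\ref{lm:fibre} is a version of Koshikawa's local
Eichler--Shimura relation \cite{Kos21}. Lemma~\ref{lm:CT} is a minuscule
instance of an argument of Braverman and Gaitsgory \cite{BG02}; on the
Fargues--Fontaine curve, see \cite[Theorem 6.1]{Ham22} for Borel subgroups and
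the general result announced in \cite{HHS}. The unipotent part of Frobenius also
figures in Castro's study \cite{Cas26} of conjectures of Hansen, where
\eqref{eq:compat} is a hypothesis. Over function fields, Gan and Lomel\'i
\cite{GL18} related Plancherel measures to excursion parameters by
globalization. To our knowledge, the local argument for Theorem~\ref{thm:B} is
new.

\subsection{Notation and conventions}

\begin{itemize}
\item Fix a prime $\ell\ne p$ and identify $k=\overline{\mathbb Q}_\ell$ with
$\mathbb C$. Half Tate twists use the positive square root of $p$. Local class
field theory is normalized as in \cite{FS}.
\item $\Gamma$ is the absolute Galois group of $K$. We write $\ab$ for the norm
character of $W$, and $\nu=\lvert\det\rvert_{K_1}$.
\item $\mathrm I_P$ and $\mathrm r_P$ are normalized parabolic induction and the
normalized Jacquet functor.
\item $\rho^\theta$ is the conjugate dual of a representation $\rho$ of $W$.
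When $K_1=K$, the word ``conjugate'' is to be ignored. Signs are those of
\cite[\S3]{GGP12}.
\end{itemize}

\section{The classical local Langlands correspondence}

\subsection{The groups and their parameters}\label{ss:groups}

Let $V$ be a nondegenerate quadratic space over $K_1=K$, or a nondegenerate
Hermitian space over a quadratic extension $K_1/K$. Let $G=G(V)$ be the identity
component of its isometry group. The dual group is $\mathrm{Sp}_{2n}$,
$\SO_{2n}$ or $\GL_n$, and we put $b(G)=-1$, $1$ or $(-1)^{n-1}$ accordingly.
Let $\Std$ be the standard representation of $\widehat G\rtimes W$. In the even
orthogonal case, $W$ acts on it through $\mathrm O_{2n}$.

For a parameter $\phi$, put $\phi^\GL=\Std\circ\phi|_{W\times\SL_2}$. This
representation is conjugate self-dual of sign $b(G)$, and it determines $\phi$
up to the conjugation allowed in Theorem~\ref{thm:A}
\cite[Theorem 8.1]{GGP12}. So, writing $\phi_\pi=\rec_G(\pi)$, we have to prove
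\begin{equation}\label{eq:goal}
\psi_\pi\cong(\phi_\pi^\sems)^\GL .
\end{equation}
A Levi subgroup of $G$ has the form
$\prod_i\Res_{K_1/K}\GL_{d_i}\times G(V_0)$. A parameter $((\rho_i)_i,\phi_0)$
of it maps to a parameter $\phi$ of $G$ with
$\phi^\GL=\phi_0^\GL\oplus\bigoplus_i(\rho_i\oplus\rho_i^\theta)$.

Until \S\ref{s:proof} we assume that $G$ is not a torus. Then $G(K)$ has compact
center. A parameter $\phi$ is discrete when $\phi^\GL$ is a sum of distinct
irreducible conjugate self-dual representations of sign $b(G)$. In that case its
centralizer $\mathfrak S_\phi\subset\widehat G$ is a finite abelian group.

The quasisplit inner form of $G$ has two pure inner forms, the trivial one $G^+$
and another one $G^-$. They correspond to the two basic elements of the Kottwitz
set, and $G$ is isomorphic to at least one of them. Let $\mathcal C$ be the
disjoint union of the sets of strongly regular elliptic conjugacy classes of
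$G^+(K)$ and $G^-(K)$. If $g\in\mathcal C$ has centralizer $S$, then its stable
class in $\mathcal C$ is a torsor under the finite group
$\mathrm H^1(K,S)=X_*(S)_\Gamma$, which is dual to $\widehat S^\Gamma$. We write
$\lambda\cdot g$ for the action.

For an irreducible representation $\pi$ of $G^\pm(K)$, let $\Theta_\pi$ be its
character multiplied by the Kottwitz sign of $G^\pm$. We view it as a function
on $\mathcal C$ that is zero on the other form. In the even orthogonal case, let
$\tilde\pi$ be the orbit of $\pi$ under the full orthogonal group; otherwise let
$\tilde\pi=\{\pi\}$. Let $\Theta_{\tilde\pi}$ be the mean of $\Theta_\pi$ over
this orbit.

\subsection{Properties of the correspondence}

For $d\geq1$, let $X$ and $X^*$ be dual isotropic spaces of dimension $d$ over
$K_1$, and put $H=G(X\oplus V\oplus X^*)$. Note that $b(H)=b(G)$. The stabilizer
of $X$ is a maximal parabolic subgroup $P\subset H$ with Levi factor
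\[
M=L\times G,\qquad L=\Res_{K_1/K}\GL_d .
\]
Plancherel measures $\mu$ are taken with respect to $M\subset H$. The following
theorem lists what we use from the endoscopic classification.

\begin{thm}[\cite{Art13,Mok15,KMSW,CZ21,Ish24}]\label{thm:LLC}\leavevmode
\begin{enumerate}
\item If $\phi_\pi$ is not discrete, then $\pi$ is a subquotient of the
representation induced from an irreducible representation $\pi'$ of a proper
Levi subgroup, such that $\phi_\pi$ is the image of $\phi_{\pi'}$.
\item Let $\phi$ be discrete. The representations of $G^+(K)$ and $G^-(K)$ with
parameter $\phi$ are square-integrable, and their orbits $\tilde\pi$ are in
bijection with the characters $\eta_{\tilde\pi}$ of $\mathfrak S_\phi$. For
$s\in\mathfrak S_\phi$ and $g\in\mathcal C$,
\begin{equation}\label{eq:ECI}
\Theta_{\phi,s}(g):=\sum_{\tilde\pi}\eta_{\tilde\pi}(s)\Theta_{\tilde\pi}(g)
=\sum_h\Delta_s(h,g)\,\mathrm S\Theta_s(h).
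\end{equation}
Here $h$ runs over the stable classes of the endoscopic group attached to
$(\phi,s)$, $\mathrm S\Theta_s$ is a stable character of that group, and
$\Delta_s$ is the Whittaker-normalized transfer factor.
\item Let $\phi$ be discrete, and let $\pi$ be a representation with parameter
$\phi$ and $\eta_{\tilde\pi}=1$. It is a representation of $G^+(K)$. If $\phi$
is trivial on $\SL_2$, then $\pi$ is supercuspidal. Otherwise $\pi$ is a
subquotient of the representation induced from an irreducible representation
$\pi'$ of a proper Levi subgroup, such that $\phi^\sems$ is the image of
$\phi_{\pi'}^\sems$.
\item Let $G$ be quasisplit and $\pi$ square-integrable, and let $\tau$ be a
unitary supercuspidal representation of $\GL_d(K_1)$ with parameter $\rho$. Up
to a nonzero constant,
\[
\mu(\tau\nu^s\boxtimes\pi)=
\gamma(s,\rho\otimes(\phi_\pi^\GL)^\vee)\,
\gamma(-s,\rho^\vee\otimes\phi_\pi^\GL)\,
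\gamma(2s,\mathrm R\circ\rho)\,\gamma(-2s,\mathrm R\circ\rho^\vee),
\]
where $\mathrm R$ is $\mathrm{Sym}^2$, $\wedge^2$ or an Asai representation,
according to the type of $G$.
\end{enumerate}
\end{thm}

For non-quasisplit even orthogonal groups, \eqref{eq:ECI} is
\cite[Theorem A]{Pen25b}. Part (3) combines M{\oe}glin's criterion for
supercuspidality (\cite[Theorem 8.4.4]{Moe07}, \cite[Theorem 3.3]{Xu17}) with
her description of the extended cuspidal support \cite{Moe14}; see also
\cite[Propositions 2.10 and 2.11]{BHN}. For (4), see
\cite[Proposition 2.3.1]{Art13} and \cite[Proposition 3.3.1]{Mok15}.

\subsection{Zeros of the Plancherel measure}

Let $\sigma=\tau\boxtimes\pi$ be a unitary supercuspidal representation of
$M(K)$, and put $\sigma_s=\tau\nu^s\boxtimes\pi$. The irreducible objects in the
Bernstein block of $\sigma$ are the $\sigma_s$. The center $\mathfrak Z$ of the
block is the ring of regular functions on this family. It is a Laurent
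polynomial ring in one variable, and $s$ is a local analytic coordinate at
$\sigma$.

\begin{lm}\label{lm:HC}
If $\mu(\sigma)=0$, then $\Pi=\mathrm I_P(\sigma)$ is irreducible, and an
element of $\mathfrak Z$ with a simple zero at $s=0$ does not annihilate
$\mathrm r_P\Pi$.
\end{lm}

\begin{proof}
By Harish-Chandra's theory \cite[\S5.4.2]{Sil79}, the vanishing of $\mu(\sigma)$
implies that $\Pi$ is irreducible and that the relative Weyl group of $M$ has a
nontrivial element, which fixes $\sigma$. By the geometric lemma,
$\mathrm r_P\Pi$ is an extension of $\sigma$ by itself. It is nonsplit, because
$\Hom(\mathrm r_P\Pi,\sigma)=\End(\Pi)=k$. If a function with a simple zero
annihilated it, so would the whole maximal ideal of $\sigma$. Then
$\mathrm r_P\Pi$ would be a supercuspidal representation with a central
character, hence semisimple.
\end{proof}

\section{The Fargues--Scholze correspondence}

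\subsection{Hecke operators and parameters}\label{ss:FS}

For a reductive group $\sG$ over $K$, let $D(\Bun_\sG)$ be the category
$D_{\mathrm{lis}}(\Bun_\sG,k)$ of \cite{FS}. Let
$j\colon[*/\sG(K)]\to\Bun_\sG$ be the open locus of trivial bundles. The functor
$j_!$ embeds the derived category of smooth representations, and it is left
adjoint to $j^*$.

In \S\ref{ss:CT} we also need sheaves on some auxiliary stacks. As in
\cite{HHS}, we use the six-functor formalism of \cite{Sch25}, base changed along
the $\ell$-adic realization. It satisfies base change, the projection formula
and excision, and on $\Bun_\sG$ it recovers $D(\Bun_\sG)$ with its Hecke
operators.

Write $\Div$ for the mirror curve of $K_1$. A representation $U$ of
$\widehat\sG\rtimes W$ defines a Hecke operator $T_U$ from sheaves on $\Bun_\sG$
to sheaves on $\Bun_\sG\times\Div$. Its values lie in a full subcategory of
$W$-equivariant objects of $D(\Bun_\sG)$, so we view $T_U$ as an endofunctor
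with an action of $W$ \cite[\S IX.2]{FS}. We have $T_UT_{U'}=T_{U\otimes U'}$,
and $T_{U^\vee}$ is both left and right adjoint to $T_U$. If $U$ is minuscule
and $W$ acts trivially on its highest weight line, then
\begin{equation}\label{eq:minuscule}
T_UB=h_{1!}h_2^*B[m](m/2),\qquad
\Bun_\sG\times\Div\xleftarrow{\ h_1\ }\Hck_U\xrightarrow{\ h_2\ }\Bun_\sG,
\end{equation}
where the fibers of $h_1$ are flag varieties of dimension $m$.

The spectral action \cite[Corollary X.1.3]{FS} extends $U\mapsto T_U$ to a
monoidal action of the vector bundles on the stack
$[Z^1(W_K,\widehat\sG)/\widehat\sG]$ of parameters. The bundle $U\otimes\cO$,
with its tautological $W$-action, acts by $T_U$. In particular, the ring
$\mathcal Z_\sG$ of global functions acts on every object, compatibly with all
morphisms and all Hecke operators. On representations it acts through the
Bernstein center. Its character on an irreducible representation $\pi$ is
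evaluation at $\rec_\sG^\FS(\pi)$.

\begin{thm}[{\cite[Theorem I.9.6]{FS}}]\label{thm:FS}
The map $\rec^\FS$ is given by class field theory for tori and by the
semisimplified classical correspondence for $\GL_n$. It is compatible with
isomorphisms of groups, products, Weil restriction, and passage to subquotients
of normalized parabolic induction.
\end{thm}

\subsection{The spectral action at one parameter}

Let $\varphi$ be a semisimple parameter of $\sG$, with maximal ideal
$\mathfrak m_\varphi\subset\mathcal Z_\sG$. Let $\cO_\varphi$ be the coordinate
ring of the closed subscheme of $Z^1(W_K,\widehat\sG)$ cut out by
$\mathfrak m_\varphi$. It is a finitely generated $k$-algebra, possibly
nonreduced, and its $\widehat\sG$-invariants are $k$. For a representation $U$
of $\widehat\sG\rtimes W$, let $R_\varphi(U)$ be the image of $k[W]$ in
$\End_{\cO_\varphi}(U\otimes\cO_\varphi)$.

\begin{lm}\label{lm:fibre}\leavevmode
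\begin{enumerate}
\item The algebra $R_\varphi(U)$ is finite-dimensional, and its simple modules
are the constituents of $U\circ\varphi$.
\item Let $A,B$ be objects of $D(\Bun_\sG)$, or of $D(\Bun_{L\times\sG})$, and
suppose that $\mathfrak m_\varphi$ annihilates $A$. A map of bundles
$\alpha\colon U\otimes\cO\to U'\otimes\cO$ that vanishes over $\cO_\varphi$
induces the zero maps
\[
T_UA\to T_{U'}A\qquad\text{and}\qquad\Hom(A,T_UB)\to\Hom(A,T_{U'}B).
\]
In particular, $k[W]$ acts on $T_UA$ and on $\Hom(A,T_UB)$ through
$R_\varphi(U)$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) The algebra lies in $(\End U\otimes\cO_\varphi)^{\widehat\sG}$, which is a
finite module over $\cO_\varphi^{\widehat\sG}=k$. The characteristic polynomial
of any of its elements has invariant, hence constant, coefficients. By the
Cayley--Hamilton theorem, the annihilator of $U\circ\varphi$ in $R_\varphi(U)$
is therefore a nil ideal.

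(2) We may work on the connected component of $\varphi$, which is the quotient
of an affine scheme by $\widehat\sG$. The Reynolds operator lets us write
$\alpha=\sum z_i\alpha_i$ with $z_i\in\mathfrak m_\varphi$ and $\alpha_i$
equivariant. Each $z_i$ annihilates $T_UA$ and $\Hom(A,-)$.
\end{proof}

\subsection{Constancy on discrete $L$-packets}

\begin{prop}\label{prop:packet}
Let $\phi$ be discrete. Then $\psi_\pi$ is the same for all representations
$\pi$ of $G^+(K)$ and $G^-(K)$ with $\phi_\pi=\phi$.
\end{prop}

\begin{proof}
Let $\mathcal K$ be the $k$-vector space with basis the irreducible
representations of $G^+(K)$ and of $G^-(K)$. Fix $\pi$ with parameter $\phi$,
and let $\mathcal K_\pi\subset\mathcal K$ be spanned by the $\pi'$ with
$\psi_{\pi'}\cong\psi_\pi$. It contains the orbit $\tilde\pi$, by
Theorem~\ref{thm:FS}.

For an irreducible representation $U$ of $\widehat G$, the cohomology of basic
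local shtuka spaces defines an endomorphism $\Mant_U$ of $\mathcal K$. It is
computed by a Hecke operator \cite[\S6.4]{HKW22}, so it preserves
$\mathcal K_\pi$. The character formula \cite[Theorem 6.5.2]{HKW22}, which
assumes no form of the local Langlands correspondence, reads
\begin{equation}\label{eq:HKW}
\Theta_{\Mant_U(x)}(g)=\sum_{\lambda\in X_*(S)}\dim U[\lambda]\;
\Theta_x(\lambda\cdot g)\qquad(x\in\mathcal K,\ g\in\mathcal C),
\end{equation}
where $S$ is the centralizer of $g$. The sign that appears there is absorbed by
our Kottwitz signs \cite[(3.3.3)]{HKW22}.

As $S$ runs over the elliptic maximal tori, the finite groups
$\widehat S^\Gamma$ meet only finitely many conjugacy classes of $\widehat G$.
Characters separate semisimple classes. So there is a $k$-linear combination $U$
of irreducible representations whose character is $1$ at the identity and $0$ on
the rest of these classes. By Fourier inversion on $\widehat S^\Gamma$, the
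weights of $U$ are equally distributed over $X_*(S)_\Gamma$, with total
multiplicity $1$. For this $U$, the right side of \eqref{eq:HKW} is the average
$\Av\Theta_x(g)$ of $\Theta_x$ over the stable class of $g$. Hence
$\Av\Theta_{\tilde\pi}=\Theta_x$ for some $x\in\mathcal K_\pi$.

Transfer factors satisfy
$\Delta_s(h,\lambda\cdot g)=\lambda(s_{h,g})\Delta_s(h,g)$, where
$s_{h,g}\in\widehat S^\Gamma$ is conjugate to $s$ \cite[Lemma A.1.1]{HKW22}. By
\eqref{eq:ECI}, the operator $\Av$ therefore fixes $\Theta_{\phi,1}$ and kills
$\Theta_{\phi,s}$ for $s\ne1$. Fourier inversion on $\mathfrak S_\phi$ gives
\[
\Theta_x=\Av\Theta_{\tilde\pi}=|\mathfrak S_\phi|^{-1}\Theta_{\phi,1}.
\]

Now let $\pi'$ have parameter $\phi$. Square-integrable characters are
orthonormal for the elliptic pairing, so $\Theta_{\pi'}$ pairs nontrivially with
$\Theta_x$. It thus pairs nontrivially with some irreducible
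$\pi''\in\mathcal K_\pi$. The elliptic pairing is the Euler characteristic of
$\operatorname{Ext}^*(\pi'',\pi')$ \cite[\S III.4]{SS97}. So the Bernstein
center has the same character on $\pi'$ and $\pi''$, and
$\psi_{\pi'}\cong\psi_{\pi''}\cong\psi_\pi$.
\end{proof}

\section{Plancherel measures and Fargues--Scholze parameters}\label{s:key}

In this section we prove Theorem~\ref{thm:B}. Let $\pi$, $\rho$ and $\tau$ be as
in that theorem, and put
\[
\sigma=\tau\boxtimes\pi,\qquad\Pi=\mathrm I_P(\sigma),\qquad
A=j_!\Pi\in D(\Bun_H).
\]
The representation $\Pi$ is irreducible by Lemma~\ref{lm:HC}. Its parameter
$\varphi=\rec_H^\FS(\Pi)$ satisfies
$\Std\circ\varphi=\rho\oplus\psi_\pi\oplus\rho$ by Theorem~\ref{thm:FS}. Write
$T=T_\Std$ and $T^\vee=T_{\Std^\vee}$ for the Hecke operators on $\Bun_H$.

\subsection{The unipotent part of Frobenius}

Fix a Frobenius element $\Phi\in W$ that is a power of a Frobenius element of
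$W_K$, and let $t_\ell$ be the $\ell$-adic tame character. Let $\mathcal V$ be a
union of finite-dimensional $\ell$-adic representations of $W$. By the monodromy
theorem and Frobenius semisimplification \cite[\S8]{Del73}, an element
$w=\Phi^n\gamma$ with $\gamma$ in inertia acts on $\mathcal V$ as
\begin{equation}\label{eq:WD}
r(w)\exp(nY)\exp(t_\ell(\gamma)N).
\end{equation}
Here $r$ is a smooth semisimple representation with the same constituents as
$\mathcal V$, the operators $Y$ and $N$ are locally nilpotent, and $Y$ commutes
with $r$ and $N$. This decomposition is functorial and compatible with tensor
products.

Let $y$ be the operator that equals $Y$ on the $\rho$-isotypic part of $r$ and
is zero on the other isotypic parts. We record two consequences of
functoriality. A $W$-submodule containing a nonzero vector of $y\mathcal V$ has
$\rho$ as a constituent. Also, if $k[W]$ acts on $\mathcal V$ through a
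finite-dimensional quotient, then $y$ acts as an element of that quotient, as
one sees from the regular module.

In particular we have an element $y\in R_\varphi(\Std)$. By
Lemma~\ref{lm:fibre} it defines an endomorphism $y$ of $TA$. Let
\[
f\colon A\longrightarrow A':=T^\vee TA
\]
be the morphism adjoint to it.

\begin{lm}\label{lm:square}
If $\rho$ does not occur in $\psi_\pi$, then $T(f)\circ y=0$.
\end{lm}

\begin{proof}
Put $\mathcal V=\Std\otimes\cO_\varphi$. Over $\cO_\varphi$, the map of bundles
that induces $T(f)\circ y$ is
\[
\mathcal V\longrightarrow\mathcal V\otimes\mathcal V^\vee\otimes\mathcal V,
\qquad v\longmapsto yv\otimes y.
\]
By Lemma~\ref{lm:fibre}(2), it suffices to show that the product of any two
matrix entries of $y$ on $\mathcal V$ is zero.

Apply the decomposition \eqref{eq:WD}, for $W_K$, to the universal parameter
over $\cO_\varphi$ in every representation of ${}^LH$. It is
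$\cO_\varphi$-linear and compatible with tensor products. Hence $r$ comes from a
parameter with values in ${}^LH(\cO_\varphi)$, and $Y$ from an element of
$\operatorname{Lie}\widehat H\otimes\cO_\varphi$ that centralizes it. So
$(\mathcal V,r)$ carries a perfect conjugate self-dual pairing of sign $b(H)$,
for which $Y$ is skew.

The $\rho$-isotypic part of $r$ is $\rho\otimes\mathcal U$, where $\mathcal U$
is a projective $\cO_\varphi$-module. Its rank is the multiplicity of $\rho$ in
$\Std\circ\varphi$, which is $2$. Since $\rho$ also has sign $b(H)$, the pairing
on $\rho\otimes\mathcal U$ is the product of the pairing on $\rho$ and a perfect
\emph{symmetric} form on $\mathcal U$; compare \cite[\S4]{GGP12}. Zariski
locally this form is a unit multiple of $\operatorname{diag}(1,-a)$, with $a$ a
unit. The skew operator $Y$ then has the shape
\[
Y|_{\mathcal U}=t\begin{pmatrix}0&a\\1&0\end{pmatrix},
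\qquad\text{so that}\qquad\tr(y^2\mid\mathcal V)=2d\,a\,t^2 .
\]
This trace is an invariant function, hence a constant. The constant is $0$
because $y$ is nilpotent. Thus $t^2=0$, and locally every entry of $y$ is a
multiple of $t$.
\end{proof}

\subsection{Constant terms of Hecke operators}\label{ss:CT}

We view an $H$-bundle as a vector bundle $\mathcal E$ with a form on the
Fargues--Fontaine curve of $K_1$. A reduction to $P$ is an isotropic subbundle
$\mathcal X\subset\mathcal E$ of rank $d$, and the associated $M$-bundle is
$(\mathcal X,\mathcal X^\perp/\mathcal X)$. Let $\Bun_M^n$ be the open and
closed substack of $\Bun_M$ where $\deg\mathcal X=n$.

Let $m$ be the dimension of the flag variety in \eqref{eq:minuscule} for $T$,
and put $\kappa=m-d+1$. With
$\Bun_M\xleftarrow{\mathfrak q}\Bun_P\xrightarrow{\mathfrak p}\Bun_H$ the
natural maps, define
\[
\CT(B)=\mathfrak q_!\mathfrak p^*B[-n\kappa]\quad\text{on }\Bun_M^n .
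\]
Up to a character twist, this is the functor $\CT_{P!}$ of \cite{HHS}. Over
$[*/M(K)]$ the stack $\Bun_P$ is $[*/P(K)]$, and $\mathfrak q_!$ takes
coinvariants under the unipotent radical, up to a power of the modulus
character. Thus there is a real constant $c$ with
\begin{equation}\label{eq:jacquet}
j^*\CT(B)\cong\mathrm r_P(j^*B)\otimes\nu^c,
\end{equation}
naturally in $B$. A trivial vector bundle has no subbundle of positive degree,
so for every smooth representation $\Xi$ of $H(K)$,
\begin{equation}\label{eq:support}
\CT(j_!\Xi)=0\quad\text{on }\Bun_M^n\text{ for }n>0 .
\end{equation}

Let $U$ be $\Std$ or $\Std^\vee$. The weights of
$Z(\widehat L)^\Gamma=\mathbb G_m$ decompose its restriction to
$\widehat M\rtimes W$ as
\[
U=U_1\oplus U_0\oplus U_{-1}.
\]
We orient $\mathbb G_m$ so that a Hecke operator of weight $i$ carries sheaves
on $\Bun_M^n$ to sheaves on $\Bun_M^{n+i}$. The $U_{\pm1}$ are minuscule
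representations of $\widehat L$ of dimension $d$, and $U_0$ is the standard
representation for $G$ or its dual.

\begin{lm}\label{lm:CT}
For $B\in D(\Bun_H)$, the object $\CT(T_UB)$ has a $W$-equivariant filtration,
natural in $B$. Its graded pieces, from subobject to quotient, are
\[
T_{U_1}\CT(B)(\kappa/2),\qquad T_{U_0}\CT(B),\qquad
T_{U_{-1}}\CT(B)(-\kappa/2).
\]
\end{lm}

\begin{proof}
Let $\mathcal Y$ be the stack that classifies a $P$-bundle
$(\mathcal E,\mathcal X)$, a point $x$ of $\Div$, and a modification
$\mathcal E'$ of $\mathcal E$ at $x$ of the type given by $U$. By
\eqref{eq:minuscule} and base change, $\mathfrak q_!\mathfrak p^*T_UB$ is
obtained by pulling $B[m](m/2)$ back to $\mathcal Y$ along $\mathcal E'$ and
taking the $!$-pushforward to $\Bun_M\times\Div$.

The modifications are parametrized by lines $l$ in a fiber of $\mathcal E$. In
the orthogonal case, $l$ is an isotropic line in the fiber at $x$. In the
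unitary case, it is any line in the fiber at $x$ or at the conjugate of $x$,
according to $U$. The group $P$ has three orbits on this flag variety. From open
to closed, they are
\[
O_1=\{l\not\subset\mathcal X^\perp\},\qquad
O_0=\{l\subset\mathcal X^\perp,\ l\not\subset\mathcal X\},\qquad
O_{-1}=\{l\subset\mathcal X\}.
\]
Send $l$ to its image in $\mathcal E/\mathcal X^\perp$,
$\mathcal X^\perp/\mathcal X$ or $\mathcal X$ respectively. This makes $O_i$ an
iterated affine bundle of rank $a_i$ over the flag variety of $M$ attached to
$U_i$, of dimension $m_i$, where
\[
(a_1,a_0,a_{-1})=(\kappa,\,d,\,0),\qquad
(m_1,m_0,m_{-1})=(d-1,\,m-2d,\,d-1).
\]

The orbits stratify $\mathcal Y$ into substacks $\mathcal Y_i$, and excision
gives the filtration. In the affine Grassmannian, $O_i$ is the
$P(B_{\mathrm{dR}}^+)$-orbit of the cocharacter of $M$ attached to $U_i$. So
$\mathcal Y_i$ is the stack of modifications of $P$-bundles of that type.
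Concretely, on $\mathcal Y_i$ the subbundle $\mathcal X$ extends to a subbundle
$\mathcal X'\subset\mathcal E'$ of degree $\deg\mathcal X-i$. If we start
instead from $(\mathcal E',\mathcal X')$, then $\mathcal E$ is given by an
arbitrary line in the orbit $O_{-i}$ for $U^\vee$. Hence the map
\[
\mathcal Y_i\longrightarrow\Hck_{U_i}\times_{h_2,\Bun_M,\mathfrak q}\Bun_P,
\]
which records the modification of $M$-bundles and the pair
$(\mathcal E',\mathcal X')$, is an iterated affine bundle of rank $a_{-i}$.

Our sheaf is pulled back from the target of this map, so pushing forward along
it contributes $[-2a_{-i}](-a_{-i})$. By base change and \eqref{eq:minuscule}
for $M$, the contribution of $\mathcal Y_i$ is therefore
\[
T_{U_i}(\mathfrak q_!\mathfrak p^*B)[e_i](e_i/2),\qquad
e_i=m-m_i-2a_{-i}=i\kappa .
\]
The shift in the definition of $\CT$ absorbs $[i\kappa]$. Everything has been
constructed over $\Div$, so it is $W$-equivariant.
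\end{proof}

\subsection{From Jacquet modules to Weil group representations}

From now on $U_i$ refers to $U=\Std$, and $T_i=T_{U_i}$. Let $\mathcal Q$ be a
finitely generated projective generator of the Bernstein block of $\sigma$, and
put $Q=j_!\mathcal Q\in D(\Bun_M)$.

\begin{lm}\label{lm:test}\leavevmode
\begin{enumerate}
\item If $U'$ is a representation of $\widehat L$ of weight $0$, then
$T_{U'}Q\cong Q^{\oplus\dim U'}$.
\item For every $B\in D(\Bun_M)$, each irreducible subquotient of the $W$-module
$\Hom(T_1Q,T_0B)$ occurs in $\psi_\pi$. Here $W$ acts through $T_0$.
\end{enumerate}
\end{lm}

\begin{proof}
The ring $\mathfrak Z$ is reduced. So an element of $\mathcal Z_M$ annihilates
$Q$ as soon as it vanishes at the parameters
$(\rho\ab^s,\rec_G^\FS(\pi))$ of all the $\sigma_s$.

(1) Since $\rho$ is irreducible, its unramified twists form a connected
component $C$ of the stack of parameters of $L$; see \cite[\S X.2]{FS}. By the
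above, $Q$ lies in the direct summand of $D(\Bun_M)$ cut out by $C$. The stack
$C$ is a gerbe banded by $Z(\widehat L)^\Gamma$ over a copy of $\mathbb G_m$. A
vector bundle of weight $0$ on $C$ descends to $\mathbb G_m$ and is therefore
trivial.

(2) By the above, the maximal ideal of $\rec_G^\FS(\pi)$ in $\mathcal Z_G$
annihilates $Q$, hence also $T_1Q$. Apply Lemma~\ref{lm:fibre}.
\end{proof}

For $B\in D(\Bun_H)$, define
\[
F(B)=\Hom\bigl(T_1Q,\CT(TB)\bigr),\qquad
F_1(B)=\Hom\bigl(T_1Q,T_1\CT(B)(\kappa/2)\bigr),
\]
with $W$ acting on the second argument only. Lemma~\ref{lm:CT} gives a natural
$W$-equivariant map $F_1(B)\to F(B)$. By adjunction, Lemma~\ref{lm:test}(1),
\eqref{eq:jacquet} and the projectivity of $\mathcal Q$, there is a natural
isomorphism of vector spaces
\begin{equation}\label{eq:F1}
F_1(B)\cong
\Hom_{M(K)}\bigl(\mathcal Q,\mathrm r_P(\mathrm H^0j^*B)\otimes\nu^c\bigr)^{\oplus d^2}.
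\end{equation}
The object $T_1Q$ lives on $\Bun_M^1$. For $B=j_!\Xi$, the other two graded
pieces vanish there by \eqref{eq:support}, so
\begin{equation}\label{eq:FF1}
F_1(j_!\Xi)\xrightarrow{\ \sim\ }F(j_!\Xi).
\end{equation}
In particular, $\Xi\mapsto F(j_!\Xi)$ is an exact functor on smooth
representations of $H(K)$.

\begin{lm}\label{lm:nonzero}
The operator $y$ is nonzero on $F(A)$.
\end{lm}

\begin{proof}
At the parameter of $\sigma_s$, the representations $U_1$ and $U_{-1}$ give
$\rho\ab^s$ and $\rho^\theta\ab^{-s}=\rho\ab^{-s}$, in some order. So at the
parameter of $\sigma_s\otimes\nu^c$, the twist $U_1(\kappa/2)$ gives
\[
\rho_s:=\rho\ab^{\epsilon s+c'},
\]
for a sign $\epsilon$ and a real constant $c'$ independent of $s$. For
$x\in k[W]$, define $z_x\in\mathfrak Z$ by $z_x(s)=\tr(x\mid\rho_s)$. We claim:
\begin{equation}\label{eq:claim}
\text{if $x$ annihilates $F(j_!\Xi)$, then $z_x$ annihilates the part of
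$\mathrm r_P\Xi$ in the block of $\sigma$.}
\end{equation}
Indeed, put $B=\CT(j_!\Xi)$, and let $x$ act on $T_1B$ through the twisted
action. By \eqref{eq:FF1}, $x\circ T_1(g)=0$ for every $g\colon Q\to B$. So the
composite
\[
B\longrightarrow T_{U_1^\vee}T_1B\xrightarrow{\ x\ }T_{U_1^\vee}T_1B
\longrightarrow B
\]
of coevaluation, $x$ and evaluation vanishes after composing with any such $g$.
This composite is the action of the function $\tr(x\mid U_1(\kappa/2))$ in
$\mathcal Z_M$. Since $\mathcal Q$ generates the block, the claim follows from
\eqref{eq:jacquet}.

Next we show that $c'=0$. Take $\Xi=\mathrm I_P(\sigma_s)$, with $s$ real and
large enough that $\Xi$ is irreducible. By Lemma~\ref{lm:fibre}, $k[W]$ acts on
$F(j_!\Xi)$ through a finite-dimensional algebra whose simple modules occur in
$\rho\ab^s\oplus\psi_\pi\oplus\rho\ab^{-s}$. If $\rho_s$ were not among them,
some $x$ would be zero in this algebra and the identity on $\rho_s$. Then
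$z_x(s)=d$, which contradicts \eqref{eq:claim} because $\sigma_s$ is a quotient
of $\mathrm r_P\Xi$. For large $s$ the only possibility is
$\rho_s\cong\rho\ab^{\epsilon s}$, so $c'=0$.

Finally, regard $\rho_s$ modulo $s^2$ as a representation of $W$ on
$\rho\otimes k[s]/(s^2)$, given by $w\mapsto\rho(w)(1+\epsilon s\log|w|)$. On
it, $y$ is multiplication by $\epsilon s\log|\Phi|$. Choose $x\in k[W]$ that
acts as $y$ on the direct sum of this module and $F(A)$. Then
$z_x(s)\equiv\epsilon ds\log|\Phi|$ modulo $s^2$, so $z_x$ has a simple zero at
$s=0$. By Lemma~\ref{lm:HC} it does not annihilate $\mathrm r_P\Pi$. By
\eqref{eq:claim}, $x$ does not annihilate $F(A)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Suppose that $\rho$ does not occur in $\psi_\pi$. By Lemmas~\ref{lm:square}
and~\ref{lm:nonzero}, the kernel of the $W$-equivariant map
$F(f)\colon F(A)\to F(A')$ contains $yF(A)\neq0$. So $\rho$ is a constituent of
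$\ker F(f)$. We reach a contradiction by showing that every constituent of
$\ker F(f)$ occurs in $\psi_\pi$. By \eqref{eq:FF1}, $F(f)$ is the composite
\[
F_1(A)\xrightarrow{\ F_1(f)\ }F_1(A')\longrightarrow F(A'),
\]
and we treat the two arrows in turn.

\smallskip
\emph{The first arrow is injective.} Choose a surjection $\Xi\to\Pi$ with $\Xi$
projective. Then $F(j_!\Xi)\to F(A)$ is surjective. By Lemma~\ref{lm:nonzero},
the composite $Tj_!\Xi\to TA\xrightarrow{y}TA$ is therefore nonzero, and so is
its adjoint $j_!\Xi\to A\xrightarrow{f}A'$. Since $\Xi$ is projective,
\[
\Hom(j_!\Xi,A')=\Hom_{H(K)}(\Xi,\mathrm H^0j^*A').
\]
Hence the map $\Pi\to\mathrm H^0j^*A'$ induced by $f$ is nonzero. It is
injective because $\Pi$ is irreducible. By \eqref{eq:F1}, $F_1(f)$ is injective.

\smallskip
\emph{The kernel of the second arrow has its constituents in $\psi_\pi$.} Let
$E$ be the quotient of $\CT(TA')$ by the first step of the filtration in
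Lemma~\ref{lm:CT}. The kernel in question is a quotient of $\Hom(T_1Q,E[-1])$,
and there is an exact sequence
\[
\Hom\bigl(T_1Q,T_0\CT(A')[-1]\bigr)\longrightarrow\Hom\bigl(T_1Q,E[-1]\bigr)
\longrightarrow\Hom\bigl(T_1Q,T_{-1}\CT(A')[-1]\bigr)
\]
whose first map is $W$-equivariant. The constituents of the left term occur in
$\psi_\pi$, by Lemma~\ref{lm:test}(2). It remains to show that the right term is
zero, and for this we may ignore Tate twists.

The right term involves $\CT(A')$ only on $\Bun_M^2$. Apply Lemma~\ref{lm:CT}
twice to $A'=T^\vee TA$. By \eqref{eq:support}, the only graded piece that
survives on $\Bun_M^2$ is $T_{U_1'}T_1\CT(A)$, where $U_1'$ is the part of
weight $1$ in $\Std^\vee$. By adjunction, the right term equals
\[
\Hom\bigl(T_{U''}Q,\CT(A)[-1]\bigr),\qquad
U''=(U_{-1}\otimes U_1'\otimes U_1)^\vee\otimes U_1 .
\]
Here $U''$ is a representation of $\widehat L$ of weight $0$. By
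Lemma~\ref{lm:test}(1) and \eqref{eq:jacquet}, this group is a direct sum of
copies of
\[
\operatorname{Ext}^{-1}_{M(K)}(\mathcal Q,\mathrm r_P\Pi\otimes\nu^c)=0 .
\]
This proves Theorem~\ref{thm:B}.\qed

\section{Proof of the compatibility theorem}\label{s:proof}

We prove \eqref{eq:goal}, and with it Theorem~\ref{thm:A}, by induction on
$\dim V$. If $G$ is a torus, both correspondences are given by class field
theory. So assume that it is not.

Suppose that $\pi$ is a subquotient of the representation induced from an
irreducible representation $\pi'$ of a proper Levi subgroup, and that
$\phi_\pi^\sems$ is the image of $\phi_{\pi'}^\sems$. Then \eqref{eq:goal}
follows from Theorem~\ref{thm:FS} and the induction hypothesis. By
Theorem~\ref{thm:LLC}(1), this settles every $\pi$ whose parameter is not
discrete.

Now let $\phi=\phi_\pi$ be discrete. By Proposition~\ref{prop:packet}, we may
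assume that $G=G^+$ and $\eta_{\tilde\pi}=1$. If $\phi$ is nontrivial on
$\SL_2$, then the previous paragraph applies, by Theorem~\ref{thm:LLC}(3).

In the remaining case $\pi$ is supercuspidal, and
$\phi^\GL=\rho_1\oplus\dots\oplus\rho_r$ with distinct irreducible conjugate
self-dual representations $\rho_i$ of $W$ of sign $b(G)$. Let $\tau_i$
correspond to $\rho_i$, and consider the formula for
$\mu(\tau_i\nu^s\boxtimes\pi)$ in Theorem~\ref{thm:LLC}(4). All four
$\gamma$-factors belong to bounded representations, so they are holomorphic at
$s=0$. The first one vanishes there, because $\rho_i\otimes(\phi^\GL)^\vee$
contains the trivial representation. By Theorem~\ref{thm:B}, every $\rho_i$
occurs in $\psi_\pi$. The $\rho_i$ are distinct and $\psi_\pi$ is semisimple of
dimension $\sum_i\dim\rho_i$, so $\psi_\pi\cong\phi^\GL$.\qed

\end{document}
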